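\documentclass{article}
\usepackage{geometry,enumerate,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{que}[thm]{Question}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Mod}{\mathbf{Mod}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\ran}{\mathrm{image}}
\newcommand{\ZF}{\mathrm{ZF}}
\newcommand{\PA}{\mathrm{PA}}

\title{Reconstructing Foundational Structures from their Symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\subsection{Introduction to a general audience}

A square can be told apart from a pentagon by someone who sees neither figure, and is only told how the symmetries of each combine with one another. Usually much is lost in passing from an object to its symmetries, since very different figures can be symmetric in the same way.

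The objects of this paper are whole universes of mathematics, such as structures satisfying the axioms of a set theory. Non-standard universes can have a vast supply of symmetries. We show that, for a natural class of them, essentially nothing is lost. If the symmetries of two such universes combine in the same way, then each universe can be defined inside the other, and the two definitions undo one another.

\subsection{Introduction for logicians}

A structure is \emph{sequential} if it can code its own finite subsets in a uniform way. Models of $\mathrm{KP}$, $\mathrm{KP}^{\mathcal P}$, $\ZF$, $\mathrm{NF}$, $\mathrm{NFU}$, the usual class theories and the usual theories of arithmetic are all sequential. Our main result, Theorem \ref{main}, is the following.

\begin{quote}
\emph{Two countable arithmetically saturated sequential structures are bi-interpretable with parameters if, and only if, their automorphism groups have subgroups of countable index that are isomorphic as abstract groups.}
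\end{quote}

Moreover, every such isomorphism is induced, on an open subgroup, by a bi-interpretation. No induction, foundation, choice or Skolem functions are assumed.

We draw two consequences. Firstly, a countable arithmetically saturated model of $\ZF$ is determined up to isomorphism by its abstract automorphism group, and this group has no outer automorphisms (Corollary \ref{ZF}). So the group settles, for example, whether the model satisfies Choice or the Continuum Hypothesis. Secondly, if two complete sequential theories have equivalent categories of models, then they have models that are bi-interpretable with parameters. For such theories with definable Skolem functions, equivalence of the categories is the same as bi-interpretability of the theories (Theorem \ref{cat}).

Let us place this among earlier results. Ahlbrandt and Ziegler \cite{AZ86}, who credit Coquand, showed that countable $\aleph_0$-categorical structures are bi-interpretable iff their automorphism groups are topologically isomorphic. For arbitrary countable structures one only obtains an infinitary bi-interpretation \cite{HMM18}. First-order reconstructions of arbitrary theories use richer invariants, such as Makkai's ultracategories \cite{Mak87} and Ben Yaacov's topological groupoids \cite{BY22}. Lascar \cite{Las82} recovered certain $\aleph_0$-categorical theories from their bare categories of models. In general, equivalence of categories of models does not imply bi-interpretability \cite{BH16}.

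Among sequential structures, the problem has mostly been studied for countable arithmetically saturated models of $\PA$. Lascar \cite{Las94} proved that they have the small index property; see \cite{Bah26} for a version over strong cuts. Kossak and Schmerl \cite{KS95} showed that the group determines the standard system. Nurkhaidarov \cite{Nur06} extracted some information about the theory, and Nurkhaidarov and Schmerl \cite{NS15} recovered the degree of its Turing jump. The opposite problem, of which groups occur for models of set theory, is studied in \cite{Ena26}.

Section \ref{sip} extends Lascar's theorem to all sequential theories, by the method of generic automorphisms \cite{HHLS93, Las94, KR07}. The main new step is the Transfer Theorem \ref{transfer}, which says that near the identity the group determines which of its subsets are type-definable. For this we write each relation on a certain pseudofinite index set as a projection of the intersection of two orbits. We then reach arbitrary type-definable sets from the index set, by a combinatorial lemma about pairs of colourings.

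\section{Tour of the theories considered}

All languages are recursive. We use the following form of Pudl\'ak's notion of sequentiality \cite{Pud85}.

\begin{dfn}
A structure is \emph{sequential} if it has a binary relation $\in$, definable without parameters, that satisfies
\[
\exists y . \forall x . x \notin y
\qquad\text{and}\qquad
\forall x . \forall y . \exists z . \forall u . (u \in z \leftrightarrow (u \in y \vee u = x)).
\]
A theory is sequential if its models are.
\end{dfn}

In $\mathrm{KP}$, $\ZF$, $\mathrm{NF}$ and $\mathrm{NFU}$ the membership relation itself will do. In $\PA$, second order arithmetic $\mathrm{Z}_2$, and the class theories $\mathrm{GB}$ and $\mathrm{KM}$, one uses the customary codings.

\begin{dfn}
An \emph{interpretation} of $\M$ in $\N$ is a bijection $i$ from $\M$ onto a definable subset of a sort of $\N^\eq$, under which the basic relations of $\M$ become definable. It extends canonically to $\M^\eq$. A \emph{bi-interpretation} is a pair of interpretations, $i$ of $\M$ in $\N$ and $j$ of $\N$ in $\M$, such that $j \circ i$ is definable in $\M$ and $i \circ j$ is definable in $\N$. It is \emph{with parameters} if a finite tuple of parameters is allowed on each side. It \emph{induces} a map $\theta$, from a subgroup $V$ of $\Aut(\M)$ to $\Aut(\N)$, if $\theta(g)(i(x)) = i(g(x))$ for all $g \in V$ and $x \in \M$.
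\end{dfn}

The following is a consequence of the \emph{solidity} of the theories named in it. It is due to Visser \cite{Vis06} for $\PA$ and to Enayat \cite{Ena16} for the others.

\begin{thm}\label{solid}
Let $T$ be one of $\PA$, $\mathrm{Z}_2$, $\ZF$ and $\mathrm{KM}$. If $(i,j)$ is a bi-interpretation with parameters between models $\M$ and $\N$ of $T$, then there is an isomorphism from $\M$ to $j(\N)$ that is parametrically definable in $\M$.
\end{thm}

\section{Motivation}

Gorbow's thesis \cite{Gor18} studies self-embeddings and automorphisms of models of set theory. It shows that the fixed points of these maps reflect fine properties of the model, and it reproves the classification of countable recursively saturated models of $\ZF$ by theory and standard system. Its last chapter proposes to study models of set theory through the categories that they form.

Behind both themes lies the question of how much of a foundational structure is recorded by its morphisms alone. Bi-interpretable structures have the same morphisms, so bi-interpretability is the most that can be recovered. We show that it can be recovered, by one argument that applies to the conventional and the stratified set theories alike.

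\section{Saturation and coding}

We write $a \equiv_c b$ if $a$ and $b$ have the same type over $c$. For a group $G$ of automorphisms, $G_c$ is the stabilizer of $c$ and $G_{(A)}$ is the pointwise stabilizer of $A$. Automorphism groups carry the topology of pointwise convergence.

A set of formulae with parameters in $\M$ is \emph{arithmetical} if it has finitely many parameters in all, and is arithmetical in the type of some finite tuple of $\M$. The structure $\M$ is \emph{arithmetically saturated} if it realizes every finitely satisfiable arithmetical set of formulae in finitely many variables. We refer to this property simply as \emph{saturation}. It passes to $\M^\eq$, to expansions by finitely many elements of $\M^\eq$, and to unions of elementary chains. Every countable structure has a countable arithmetically saturated elementary extension.

\textbf{From now on, $\M$ and $\N$ are countable, arithmetically saturated and sequential, and $G = \Aut(\M)$.}

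A subset of a finite product of sorts of $\M^\eq$ is \emph{closed} if it is the set of realizations of an arithmetical set of formulae.

\begin{lemma}\label{closed}
\begin{enumerate}[{\normalfont (a)}]
\item $a \equiv_c b$ iff $a$ and $b$ are in the same $G_c$-orbit. Such orbits are closed.
\item Finite products, finite intersections and projections of closed sets are closed.
\item Two disjoint closed sets are separated by a definable set. If both are $G_c$-invariant, it can be taken definable over $c$.
\item If a relation definable over $c$ is an equivalence relation on a $G_c$-invariant closed set, then it is one on some superset definable over $c$.
\item A function on a definable set is definable if its graph is closed.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) is the usual back-and-forth, and (b) is immediate from saturation. If a closed set defined by $\Sigma(x,p)$ is $G_c$-invariant, then it is the set of $x$ such that $\Sigma(x,p')$ holds for some $p' \equiv_c p$. So it is defined by an arithmetical set of formulae over $c$. Now (c) and (d) follow from saturation. For (e), the complement of the graph is closed by (b), so (c) applies.
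\end{proof}

The Kuratowski construction gives codes for ordered pairs. Codes need not be unique, but the two projections are definable. So every finite tuple is definable from a single element, and the $G_a$ with $a \in \M$ form a base at the identity. For each arity there is a uniformly definable family of relations that includes all the finite ones. We call its members \emph{coded}, and let variables range over coded sets and functions. Iterating the projections gives a recursive list of definable functions $d \mapsto (d)_n$, for standard $n$, such that every finite sequence is an initial part of some $((d)_n)_{n<\omega}$. Sequences of this form are also called \emph{coded}.

Fix a recursive injection that assigns to each formula $\phi(y,x_0,\dots,x_k)$ a number $n(\phi) > k$. We call $d$ a \emph{model code} if for all such $\phi$,
\[
\M \models (\exists y . \phi(y,(d)_0,\dots,(d)_k)) \rightarrow \phi((d)_{n(\phi)},(d)_0,\dots,(d)_k).
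\]
This is a recursive set of conditions. By saturation, every element is $(d)_0$ for some model code $d$. By the Tarski Test, $\M_d = \{(d)_n \mid n < \omega\}$ is then an elementary submodel. We put
\[
U_d = G_{(\M_d)}.
\]
This is an open subgroup, since $G_d \subseteq U_d \subseteq G_{(d)_0}$.

\begin{lemma}\label{place}
Suppose that all terms of a finite or coded sequence $(x_n)$ have the same type over $\K \preceq \M$. Let $c$ be a finite tuple from $\K$ and let $y \in \M$. Then there is $y' \equiv_c y$ such that all the $x_n$ have the same type over $(c,y')$.
\end{lemma}
\begin{proof}
The conditions on $y'$ are recursive, and each finite part of them is satisfied by an element of $\K$.
\end{proof}

\section{Automorphism groups of sequential structures}

\subsection{The small index property}\label{sip}

$G$ acts on $G^n$ by simultaneous conjugation.

\begin{lemma}\label{wap}
Let $c \in \M$. Every non-empty open subset of $G^n$ has a non-empty open subset $O$ such that, for all non-empty open $O_1, O_2 \subseteq O$, some $G_c$-conjugate of $O_2$ meets $O_1$.
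\end{lemma}
\begin{proof}
We may assume that the given set is $\{\vec g \mid g_i a = b_i \text{ for all } i\}$. Enumerate the formulae $\phi_l(x,y_1,\dots,y_n,c)$, and put
\[
E(\vec g) = \{l \mid \M \models \phi_l(x,g_1x,\dots,g_nx,c) \text{ for some } x\}.
\]
Call a finite set \emph{consistent} if it is included in $E(\vec g)$ for some $\vec g$ in the given set. By Lemma \ref{closed}(a) and saturation, this says that a certain recursive set of formulae over $a,\vec b,c$ is finitely satisfiable. So consistency is $\Pi^0_1$ in $\tp(a,\vec b,c)$. Build a set $A$ by going through $l = 0,1,\dots$ and adding $l$ whenever consistency is preserved. Then $A$ is arithmetical in this type. By saturation there are $s,t_1,\dots,t_n$ with $(a,s) \equiv (b_i,t_i)$ for all $i$, and with $\phi_l((s)_l,(t_1)_l,\dots,(t_n)_l,c)$ for all $l \in A$. Put
\[
O = \{\vec g \mid g_i(a,s) = (b_i,t_i) \text{ for all } i\}.
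\]
For $\vec g \in O$ we have $A \subseteq E(\vec g)$, and hence $A = E(\vec g)$ by construction of $A$.

We may assume that $O_1$ is given by the conditions $g_i x = y_i$, and $O_2$ by the conditions $g_i x' = y'_i$. Consider the following conditions on $x'',\vec y\,''$:
\[
(x'',\vec y\,'') \equiv_c (x',\vec y\,'), \qquad (x,x'') \equiv (y_i,y''_i) \text{ for all } i.
\]
Fix $\vec g \in O_1$. As $E$ is constant on $O$, each finite part of these conditions is satisfied by a tuple of the form $(x'',g_1x'',\dots,g_nx'')$. So they are realized. If $f \in G_c$ sends $(x',\vec y\,')$ to $(x'',\vec y\,'')$, then $fO_2f^{-1}$ meets $O_1$.
\end{proof}

The rest of the argument follows \cite{HHLS93, KR07}.

\begin{thm}[Lascar-style]\label{SIP}
Every subgroup of countable index in $G$ is open.
\end{thm}
\begin{proof}
Let $D_n$ be the set of $\vec g \in G^n$ such that, for every $c$, the $G_c$-orbit of $\vec g$ is comeagre in a neighbourhood of $\vec g$. We claim that $D_n$ is comeagre. By Lemma \ref{wap}, for comeagre many $\vec g$ all these orbits are somewhere dense. For such $\vec g$ they are non-meagre: otherwise, by the Baire Category Theorem, some coset $fG_{c'}$ would map $\vec g$ into a nowhere dense set, and the $G_{c'}$-orbit would be nowhere dense. An orbit is analytic, so a non-meagre one is comeagre in some open set. By invariance it is then comeagre in a neighbourhood of each of its points. This proves the claim.

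If $\vec g \in D_n$, then $(\vec g,y) \in D_{n+1}$ for comeagre many $y$. Indeed, this holds for comeagre many $\vec g$ by the Kuratowski--Ulam Theorem, it is invariant under conjugation, and members of $D_n$ have non-meagre orbits.

Suppose that $H$ has countable index and is not open. Then $H$ is non-meagre, so its closure $\bar H$ is an open subgroup, different from $H$. By translation, both $H$ and $\bar H \setminus H$ are non-meagre in every non-empty open subset of $\bar H$. We obtain:
\begin{quote}
$(*)$ For $\vec g \in D_n$ and $c \in \M$, there are $y_0 \in H$, $y_1 \notin H$ and $v \in G_c$, such that $(\vec g,y_0), (\vec g,y_1) \in D_{n+1}$ and $v^{-1}(\vec g,y_0)v = (\vec g,y_1)$.
\end{quote}
To see this, pick $y \in \bar H$ with $(\vec g,y) \in D_{n+1}$, and an open neighbourhood $O$ of $(\vec g,y)$ in which its $G_c$-orbit is comeagre. Every member of $D_{n+1} \cap O$ lies in this orbit, and there are such members $(\vec g,y_0)$ and $(\vec g,y_1)$ with $y_0 \in H$ and $y_1 \notin H$.

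Enumerate $\M$. For $s \in 2^{<\omega}$ we define $f_s, k_s \in G$ and $\vec g_s \in D_{|s|}$, starting from $f_\varnothing = \mathrm{id}$. Apply $(*)$ to $\vec g_s$, with $c$ coding the first $|s|$ elements of $\M$ and their preimages under $f_s$. Put
\[
k_s = f_sy_0f_s^{-1}, \quad f_{s0} = f_s, \quad f_{s1} = f_sv, \quad \vec g_{s0} = (\vec g_s,y_0), \quad \vec g_{s1} = (\vec g_s,y_1).
\]
Inductively, $\vec g_s$ lists the elements $f_s^{-1}k_tf_s$ for the proper initial segments $t$ of $s$. Along each $\sigma \in 2^\omega$ the $f_s$ converge to some $f_\sigma \in G$. If $\sigma$ extends $s0$ and $\tau$ extends $s1$, then $f_\sigma^{-1}k_sf_\sigma \in H$ and $f_\tau^{-1}k_sf_\tau \notin H$, so $f_\sigma H \neq f_\tau H$. Thus $H$ has uncountable index, a contradiction.
\end{proof}

\subsection{Closed subsets of automorphism groups}

A set $C \subseteq \Aut(\M)^k$ is \emph{$\M$-closed} if there are $a \in \M$ and a closed $X \subseteq \M^k$ such that
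\[
C = \{\vec g \in \Aut(\M)^k \mid (g_1a,\dots,g_ka) \in X\}.
\]
We may take $X$ inside the $k$-th power of the orbit of $a$, and we may replace $a$ by any element from which it is definable. The $\N$-closed subsets of $\Aut(\N)^k$ are defined in the same way. These notions should not be confused with topological closedness.

\begin{lemma}\label{ops}
The $\N$-closed sets include the cosets $g\Aut(\N)_b$, and are preserved by finite products, finite intersections and projections. If $A \subseteq \Aut(\N)$ and $C \subseteq \Aut(\N)^k$ are $\N$-closed, then so is
\[
AC = \{(hg_1,\dots,hg_k) \mid h \in A,\ \vec g \in C\}.
\]
\end{lemma}
\begin{proof}
The first sentence follows from Lemma \ref{closed}. For the second, choose $b$ such that $A = \{h \mid hb \in Y\}$ and $C = \{\vec g \mid \N \models \Sigma(g_1b,\dots,g_kb,b)\}$, where $Y$ is a closed subset of the orbit of $b$ and $\Sigma$ is arithmetical without further parameters. Then $\vec g \in AC$ iff $\Sigma(g_1b,\dots,g_kb,y)$ holds for some $y \in Y$.
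\end{proof}

\textbf{Until the end of Section \ref{sectransfer}, we assume that the topological group $G = \Aut(\M)$ is an open subgroup of $\Aut(\N)$.} Model codes and types refer to $\M$. The next proof uses the familiar fact that two realizations of a type over a model have a common coheir.

\begin{lemma}\label{Ud}
For every model code $d$, the group $U_d$ is $\N$-closed, and so are its left cosets.
\end{lemma}
\begin{proof}
Choose $b \in \N$ with $V = \Aut(\N)_b \subseteq U_d$. Then choose $a \in \M$, from which $d$ is definable, with $G_a \subseteq V$. The sets $\{n \mid \M \models \phi((d)_n,a)\}$ form a Boolean algebra. Those that come from formulae in $\tp(a/\M_d)$ have the finite intersection property, since $\M_d \preceq \M$. Extend them to an ultrafilter on this algebra that is arithmetical in $\tp(a)$. Let $r(x,a)$ be the corresponding complete type over $a$. It extends $\tp(a/\M_d)$, so it is realized by $ga$ for some $g \in U_d$.

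Let $u \in U_d$. Since $u$ fixes each $(d)_n$, the set $r(x,a) \cup r(x,ua)$ is finitely satisfiable in $\M_d$. Let $a'$ realize it. Then $a' = vga$ and $u^{-1}a' = v'ga$ for some $v,v' \in G_a$, whence $u \in G_a\,g\,G_a\,g^{-1}G_a$. It follows that $U_d = V(gV)(g^{-1}V)$. This is $\N$-closed by Lemma \ref{ops}, and so is $hU_d = (hV)U_d$.
\end{proof}

For a model code $d$, let $\Omega_d$ be its $G$-orbit. For $x = gd \in \Omega_d$, put $[x] = gU_d$. Note that $[x] = [y]$ implies $(x)_0 = (y)_0$. A subset of $\Omega_d$ is \emph{scattered} if distinct members have distinct $0$-th entries. For a relation $R \subseteq \Omega_{d_1} \times \dots \times \Omega_{d_k}$, put
\[
R^\uparrow = \bigcup_{\vec x \in R} [x_1] \times \dots \times [x_k] \subseteq G^k.
\]
We call $R$ \emph{good} if $R^\uparrow$ is $\N$-closed. Lemmata \ref{ops} and \ref{Ud} immediately give:

\begin{lemma}\label{good}
\begin{enumerate}[{\normalfont (a)}]
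\item Singletons are good. Products and projections of good relations are good, and so are their images under members of $G$.
\item If $R$ is good and $w$ is a model code, then $U_wR = \{g\vec x \mid g \in U_w,\ \vec x \in R\}$ is good.
\item If $R$ and $R'$ are good, and their first coordinates all lie in one scattered set, then $\{(x,\vec y,\vec z) \mid (x,\vec y) \in R \wedge (x,\vec z) \in R'\}$ is good.
\end{enumerate}
\end{lemma}

\subsection{The Transfer Theorem}\label{sectransfer}

Fix a model code $d$ such that $(d)_0$ has an infinite orbit. One exists by saturation, since $\M$ is infinite. Then $\Omega_d$ has infinite scattered subsets.

\begin{lemma}\label{index}
There are infinite scattered coded sets $I, J \subseteq \Omega_d$, such that every parametrically definable $R \subseteq I \times J$ is good.
\end{lemma}
\begin{proof}
Let $\Psi(w,w',I,J,R)$ be the recursive set of conditions saying the following.
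\begin{enumerate}[(i)]
\item $w$ and $w'$ are model codes. Their $0$-th entries code functions $u$ and $v$, whose domains include $I \times J$ and whose values have the type of $d$.
\item $u(z) = v(z)$ for all $z \in R$.
\item $(u(z))_0 = (v(z'))_0$ only if $z = z' \in R$.
\item All $z \in I \times J$ have the same type over $w$, and the same type over $w'$.
\end{enumerate}
We claim that there are infinite scattered coded sets $I,J \subseteq \Omega_d$, such that for each formula $\phi(z,p)$ and each finite part $\Psi_0$ of $\Psi$,
\[
\M \models \forall p . \exists w . \exists w' . \bigwedge \Psi_0(w,w',I,J,\{z \in I \times J \mid \phi(z,p)\}).
\]
These are recursive conditions on $I$ and $J$, with parameter $d$. So, given $n$ and a finite set $\Delta$ of formulae, it suffices to find scattered $n$-element sets $I,J \subseteq \Omega_d$ such that every $R \subseteq I \times J$ has witnesses $w,w'$ to (i)--(iv), with (iv) restricted to $\Delta$-types.

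By the bipartite Ramsey Theorem, there is a finite scattered $B \subseteq \Omega_d$ such that every colouring of $B^2$ with $2^{|\Delta|}$ colours is constant on a product of two $n$-element sets. List $B^2$ as $z_1,\dots,z_l$, and let $t_0,t_1,\dots$ list an infinite scattered set. For each increasing tuple $k_1 < \dots < k_l$, choose a model code whose $0$-th entry codes the function $z_s \mapsto t_{k_s}$. Colour the tuple by the sequence of $\Delta$-types of $z_1,\dots,z_l$ over the chosen code. By Ramsey's Theorem we may pass to a subsequence of the $t_k$ on which this colouring is constant. Now the $\Delta$-type of each $z_s$ is independent of the tuple. Choose $I \times J \subseteq B^2$ on which this $\Delta$-type is constant. Given $R \subseteq I \times J$, put
\[
u(z_s) = t_{2s}, \qquad
v(z_s) = \begin{cases} t_{2s} & \text{if } z_s \in R,\\ t_{2s-1} & \text{otherwise.}\end{cases}
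\]
Both functions come from increasing tuples, and their chosen model codes are the required witnesses. This proves the claim.

Let $I,J$ be as in the claim, and let $R \subseteq I \times J$ be definable. By saturation there are $w,w'$ satisfying all of $\Psi$. Fix $z_0 \in I \times J$, and consider the orbits
\[
O = U_w\{(z_0,u(z_0))\}, \qquad O' = U_{w'}\{(z_0,v(z_0))\}.
\]
They are good by Lemma \ref{good}. Since $U_w$ fixes the code of $u$, the orbit $O$ is included in the graph of $u$. By (iv) it includes the graph of $u$ restricted to $I \times J$. The same holds for $O'$ and $v$. By (ii) and (iii), $R^\uparrow$ is therefore the projection of $O^\uparrow \cap O'^\uparrow$ that forgets the last coordinate. So $R$ is good.
\end{proof}

A pair $(I,J)$ as in Lemma \ref{index} is called an \emph{index pair}. Conjugates of index pairs are index pairs.

\begin{dfn}
Let $(I,J)$ be an index pair, and let $f,f'$ be coded functions on a coded set $D \subseteq I$. A \emph{link} from $f$ to $f'$ consists of a model code $w$, whose $0$-th entry codes a function $W$ with $\dom(W) \subseteq J$, and coded functions $\iota,\iota' : D \rightarrow \dom(W)$, such that
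\[
f = W \circ \iota, \qquad f' = W \circ \iota', \qquad \iota(j) \equiv_w \iota'(j) \text{ for all } j \in D.
\]
\end{dfn}

\begin{lemma}\label{link}
Let $e$ be a model code. Suppose that $f : D \rightarrow \Omega_e$ has a good graph, and that there is a link from $f$ to $f'$. Then $f'$ maps into $\Omega_e$ and has a good graph.
\end{lemma}
\begin{proof}
$f'(j)$ is conjugate to $f(j)$, which gives the first claim. The graphs of $\iota$ and $\iota'$ are good by Lemma \ref{index}. By Lemma \ref{good}(a,c), so is $R = \{(\iota(j),f(j)) \mid j \in D\}$. Hence $U_wR$ is good. It is included in the graph of $W$, so its first coordinates lie in $J$. It contains $(\iota'(j),f'(j))$ for each $j \in D$. Thus the graph of $f'$ is the composite of the graph of $\iota'$ with $U_wR$, and Lemma \ref{good}(a,c) applies again.
\end{proof}

The next lemma provides the links. It is where we do without Skolem functions and definable types.

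\begin{lemma}[Two colourings]\label{colour}
Let $x_0,\dots,x_n$ have the same type over $\K \preceq \M$, and let $c \in \K$. Let $\mathcal X$ be a non-empty $G_c$-invariant set of colourings of $\M$ with colours from a fixed finite set. Then there are $\chi_1,\chi_2 \in \mathcal X$ and $z_1,\dots,z_n \in \M$ such that, for $1 \leq s \leq n$,
\[
\chi_1(z_s) = \chi_1(x_0) \quad\text{and}\quad \chi_2(z_s) = \chi_2(x_s).
\]
\end{lemma}
\begin{proof}
Choose $\chi_1,\chi_2 \in \mathcal X$ such that $E = \{(\chi_1(y),\chi_2(y)) \mid y \in \M\}$ is maximal under inclusion. Choose a finite $F \subseteq \M$ on which all pairs in $E$ are attained. By Lemma \ref{place}, after moving $\chi_1$, $\chi_2$ and $F$ by a member of $G_c$, we may assume that $x_0,\dots,x_n$ have the same type over $F \cup \{c\}$.

Given $s$, take $g \in G_c$ that fixes $F$ pointwise and sends $x_0$ to $x_s$. The pair $(\chi_1,\chi_2 \circ g)$ is in $\mathcal X^2$ and agrees with $(\chi_1,\chi_2)$ on $F$. So it attains every member of $E$, and by maximality it attains nothing else. At $x_0$ it attains $(\chi_1(x_0),\chi_2(x_s))$. Hence this pair is in $E$, which provides $z_s$.
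\end{proof}

\begin{thm}[Transfer]\label{transfer}
Suppose that $G = \Aut(\M)$ is an open subgroup of $\Aut(\N)$, and let $\K \preceq \M$. Then every $\M$-closed set $C \subseteq (G_{(\K)})^k$ is $\N$-closed.
\end{thm}
\begin{proof}
We may assume that $C \neq \varnothing$. Let $C$ be defined by means of $a \in \M$, and let $e$ be a model code with $(e)_0 = a$. The set
\[
Y = \{(g_1e,\dots,g_ke) \mid \vec g \in C\} \subseteq \Omega_e^k
\]
is closed, and $Y^\uparrow = C$ because $U_e \subseteq G_a$. We need to show that $Y$ is good. Choose a model code $p$ whose $0$-th entry codes the parameters of $Y$, so that $Y$ is $U_p$-invariant.

The set of formulae over $p$ that hold of some member of $Y$ is arithmetical. So by saturation there is a sequence $(\vec y_s)_{1 \leq s < \omega}$ in $Y$, coded in each coordinate, such that each of these formulae holds of some $\vec y_s$. All coordinates of all the $\vec y_s$ have the same type as $e$ over $\K$. Apply Lemma \ref{place} to a model code whose $0$-th entry codes an index pair. We obtain an index pair $(I,J)$, with a code $c$ lying in some $\K' \preceq \M$, such that all these coordinates have the same type as $e$ over $\K'$.

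We claim that there are a coded $D \subseteq I$ and coded functions $f_l, f'_l$ on $D$, for $1 \leq l \leq k$, such that:
\begin{enumerate}[(i)]
\item $f = (f_1,\dots,f_k)$ maps $D$ into $Y$, and every $\vec y_s$ is a value of $f$;
\item for each $l$, there is a link from the constant function with value $e$ to $f'_l$, and a link from $f'_l$ to $f_l$.
\end{enumerate}
With variables for the links, this is an arithmetical set of conditions. We check that it is finitely satisfiable. Suppose that a finite part mentions only $\vec y_1,\dots,\vec y_n$, and that it requires $\iota(j) \equiv_w \iota'(j)$ only for the formulae in a finite set $\Delta$. Let $D$ consist of distinct $j_1,\dots,j_n \in I$, and put $f(j_s) = \vec y_s$.

Say that a colouring $\chi : \M \rightarrow \mathcal P(\Delta)$ is \emph{framed on} a finite set $F$ if the following holds. There is a model code $w$, whose $0$-th entry codes a function $W$ with $\dom(W) \subseteq J$, such that each $y \in F$ is $W(i)$ for some $i$ whose $\Delta$-type over $w$ is $\chi(y)$. This depends only on the restriction of $\chi$ to $F$, and it passes to subsets of $F$. Since $J$ is infinite, some colouring is framed on any given $F$. By compactness of $\mathcal P(\Delta)^{\M}$, the set $\mathcal X$ of colourings that are framed on every finite set is non-empty. Clearly it is $G_c$-invariant.

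Fix $l$, and apply Lemma \ref{colour} to $\K'$, $\mathcal X$, $x_0 = e$ and $x_s = f_l(j_s)$. Put $f'_l(j_s) = z_s$. As $\chi_1$ is framed on $\{e,z_1,\dots,z_n\}$, we obtain the first link, restricted to $\Delta$. As $\chi_2$ is framed on $\{z_1,\dots,z_n,x_1,\dots,x_n\}$, we obtain the second. This proves the claim.

The set $D$ is a projection of $D \times J$, so $D \times \{e\}$ is good. Two applications of Lemma \ref{link} show that each $f_l$ has a good graph. By Lemma \ref{good}(a,c), $\ran(f)$ is good. Finally, let $\vec y \in Y$. By (i) and the choice of the $\vec y_s$, the conditions $j \in D$ and $f(j) \equiv_p \vec y$ are finitely satisfiable, and hence realized. Therefore $Y = U_p\,\ran(f)$, which is good by Lemma \ref{good}(b).
\end{proof}

\subsection{Characterizations}

The Transfer Theorem concerns single orbits, whereas a sort is a union of infinitely many. The following lemma bridges the gap.

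\begin{lemma}\label{present}
For each non-empty sort $S$ of $\M^\eq$, there are $a \in \M$, a partial function $t$ definable without parameters, and an $\M$-closed $C \subseteq G^2$ invariant under left translation, such that $(g,h) \mapsto t(ga,ha)$ maps $C$ onto $S$.
\end{lemma}
\begin{proof}
First let $S = \M$. Take $d$ with an infinite orbit. By saturation there is a coded function $W$ whose domain is included in this orbit, and whose image includes $\M_e$ for some model code $e$. For any $x$, the conditions $x' \in \ran(W)$ and $x' \equiv x$ are finitely satisfiable in $\M_e$. So every element is conjugate to a value of $W$. Hence
\[
(g,h) \mapsto (gW)(hd) \quad\text{maps}\quad C = \{(g,h) \mid hd \in \dom(gW)\} \quad\text{onto } \M.
\]
Let $a$ code $(W,d)$. Any other sort is the image of $\M$ under a partial function definable without parameters. We compose with that function and restrict $C$ accordingly.
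\end{proof}

Such a map $C \rightarrow S$ is called a \emph{presentation} of $S$. It is $G$-equivariant.

\begin{lemma}\label{biint}
Suppose that $\Aut(\M)$ and $\Aut(\N)$ are identified with one group $G$, in such a way that the $\M$-closed and the $\N$-closed subsets of $G^k$ coincide for all $k$. Then the identification is induced by a bi-interpretation without parameters.
\end{lemma}
\begin{proof}
Fix presentations of all non-empty sorts of $\M^\eq$ and $\N^\eq$. Consider a finite product of sorts, taken from either structure. Call a subset of it \emph{closed} if its preimage under the product of the presentations is $\M$-closed, equivalently $\N$-closed. If all the sorts come from the same structure, this agrees with the earlier notion, by Lemma \ref{closed}(b). Closed sets in this sense are preserved by products, intersections and projections. In particular, they are preserved by composition of relations.

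We first show that each sort $S$ of $\M^\eq$ has an equivariant injection, with closed graph, into a sort of $\N^\eq$. Let $\pi : C \rightarrow S$ be its presentation. The set $C$, and the preimages under $\pi$ of equality and of inequality, are $\N$-closed. Choose $b \in \N$ by means of which all three are defined, and put $Y = \{(gb,hb) \mid (g,h) \in C\}$. The two preimages give complementary invariant closed relations on $Y$. By Lemma \ref{closed}(c,d), the first is the restriction to $Y$ of an equivalence relation $E$ on some $Y_0 \supseteq Y$, both definable without parameters. Then
\[
i(\pi(g,h)) = (gb,hb)/E
\]
defines an equivariant injection $i : S \rightarrow S' = Y_0/E$. The preimage of its graph is $\N$-closed, as required. By symmetry, the same holds with $\M$ and $\N$ interchanged.

Next we show that $i(S)$ is definable. Take such an injection $j$ from $S'$ into a sort $S''$ of $\M^\eq$. The map $j \circ i$ has a closed graph, so it is definable in $\M$ by Lemma \ref{closed}(e). Hence
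\[
S' \setminus i(S) = j^{-1}\big(S'' \setminus j(i(S))\big)
\]
is closed. Since $i(S)$ is closed too, and both sets are invariant, they are definable without parameters.

Now take $S = \M$. If $R \subseteq \M^n$ is definable without parameters, then $i(R)$ and $i(\M^n \setminus R)$ are disjoint invariant closed sets with union $i(\M)^n$. So they are definable without parameters, and $i$ is an interpretation of $\M$ in $\N$. In the same way we obtain an interpretation $i'$ of $\N$ in $\M$. The extensions of $i$ and $i'$ to imaginary sorts also have closed graphs. So $i' \circ i$ and $i \circ i'$ have invariant closed graphs, and are definable without parameters. The bi-interpretation induces the identification because $i$ is equivariant.
\end{proof}

\begin{thm}[Ahlbrandt-Ziegler-style]\label{main}
Let $\M$ and $\N$ be countable arithmetically saturated sequential structures. The following are equivalent:
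\begin{enumerate}[{\normalfont (a)}]
\item $\M$ and $\N$ are bi-interpretable with parameters.
\item $\Aut(\M)$ and $\Aut(\N)$ have topologically isomorphic open subgroups.
\item $\Aut(\M)$ and $\Aut(\N)$ have subgroups of countable index that are isomorphic as abstract groups.
\end{enumerate}
Moreover, every isomorphism as in {\normalfont (c)} is induced, on an open subgroup, by a bi-interpretation with parameters. If in both structures the definable elements form an elementary submodel, then every isomorphism $\Aut(\M) \rightarrow \Aut(\N)$ is induced by a bi-interpretation without parameters.
\end{thm}
\begin{proof}
(a) $\Rightarrow$ (b): If $(i,j)$ is a bi-interpretation with parameters $a \in \M$ and $b \in \N$, then it induces a topological isomorphism between $\Aut(\M)_{a,j(b)}$ and $\Aut(\N)_{b,i(a)}$.

(b) $\Rightarrow$ (c): Open subgroups have countable index.

(c) $\Rightarrow$ (a): Let $\theta : H \rightarrow H'$ be an isomorphism between subgroups of countable index. By Theorem \ref{SIP}, $H$ and $H'$ are open, and $\theta$ and $\theta^{-1}$ send open subgroups to open subgroups. So $\theta$ is a homeomorphism, and we use it to identify $H$ with $H'$.

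Choose $c \in \M$ with $\Aut(\M)_c \subseteq H$, and a model code $e$ with $(e)_0 = c$. The open subgroup $U = U_e$ fixes $\M_e$ pointwise. By Theorem \ref{transfer}, applied to $(\M,c)$, every $\M$-closed subset of $U^k$ is $\N$-closed. By symmetry, there is an open subgroup $U'$ such that every $\N$-closed subset of $U'^k$ is $\M$-closed. Choose $b_0 \in \N$ and $a \in \M$ with
\[
\Aut(\M)_a \subseteq V = \Aut(\N)_{b_0} \subseteq U \cap U'.
\]
For subsets of $V^k$ the two notions of closedness agree. In particular, $V$ is $\M$-closed. So the relation $\{(g,h) \in V^2 \mid ga = ha\}$ and its complement in $V^2$ are $\M$-closed, and hence $\N$-closed. Choose $b \in \N$ by means of which both are defined. By Lemma \ref{closed}(c,d), there is an equivalence relation $E$, definable over $b_0$, such that for $g,h \in V$,
\[
ga = ha \Leftrightarrow gb \mathrel{E} hb.
\]
Let $b_1 \in \N^\eq$ be the $E$-class of $b$. Then $\Aut(\M)_a = \Aut(\N)_{b_0,b_1}$. So Lemma \ref{biint} applies to the expansions $(\M,a)$ and $(\N,b_0,b_1)$. It yields a bi-interpretation with parameters that induces $\theta$ on $\Aut(\M)_a$.

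For the last statement, apply Theorem \ref{transfer} in both directions, with $\K$ the submodel of definable elements. Its pointwise stabilizer is the whole group, so Lemma \ref{biint} applies directly to $\M$ and $\N$.
\end{proof}

\begin{cor}\label{ZF}
Let $T$ be one of $\ZF$, $\mathrm{KM}$, $\mathrm{Z}_2$ and $\PA$, and let $\M$ and $\N$ be countable arithmetically saturated models of $T$. The following are equivalent:
\begin{enumerate}[{\normalfont (a)}]
\item $\M \cong \N$.
\item $\Aut(\M) \cong \Aut(\N)$ as abstract groups.
\item $\Aut(\M)$ and $\Aut(\N)$ have isomorphic subgroups of countable index.
\end{enumerate}
Moreover, every isomorphism $\theta : \Aut(\M) \rightarrow \Aut(\N)$ has the form $g \mapsto \sigma g \sigma^{-1}$, for a unique isomorphism $\sigma : \M \rightarrow \N$.
\end{cor}
\begin{proof}
Among the implications, only (c) $\Rightarrow$ (a) needs proof. Given an isomorphism $\theta$ as in (c), Theorems \ref{main} and \ref{solid} yield an isomorphism $\sigma : \M \rightarrow \N$ with $\theta(g) = \sigma g\sigma^{-1}$ for all $g$ in some open subgroup $V$.

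For the last statement, we first show that an automorphism $\tau$ of $\M$ that commutes with some $G_c$ is the identity. Take the presentation $(g,h) \mapsto (gW)(hd)$ of $(\M,c)$ from the proof of Lemma \ref{present}. For $(g,h)$ in its domain we have
\[
\tau\big((gW)(hd)\big) = (g\tau W)(h\tau d).
\]
So $\tau$ has a closed graph, and is parametrically definable. By $\in$-induction, or by induction, together with extensionality, such an automorphism of a model of $T$ is the identity.

Now let $\theta$ be defined on all of $G$, and put $\Theta(g) = \sigma^{-1}\theta(g)\sigma$. This is an automorphism of $G$ that fixes $V$ pointwise. For $v \in V \cap gVg^{-1}$ we have $\Theta(g)^{-1}v\,\Theta(g) = \Theta(g^{-1}vg) = g^{-1}vg$. Thus $\Theta(g)g^{-1}$ commutes with an open subgroup, and so $\Theta(g) = g$. Finally, $\sigma$ is unique because the centre of $G$ is trivial, by the previous paragraph.
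\end{proof}

Let $\Mod(T)$ be the category of all models of $T$, with elementary embeddings as morphisms. We regard it as an abstract category, with no forgetful functor or ultraproducts given.

\begin{thm}\label{cat}
Let $T$ and $T'$ be complete sequential theories such that $\Mod(T)$ and $\Mod(T')$ are equivalent.
\begin{enumerate}[{\normalfont (a)}]
\item $T$ and $T'$ have countable models that are bi-interpretable with parameters.
\item If both extend $\ZF$, in its own language, then $T = T'$. The same holds for $\mathrm{KM}$, $\mathrm{Z}_2$ and $\PA$.
\item If both have definable Skolem functions, then they are bi-interpretable.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\mathbf F$ be an equivalence. Directed colimits in these categories are unions, and $\mathbf F$ preserves them. A model is countable iff every morphism from it into the colimit of a countably directed system factors through a term of the system. So $\mathbf F$ preserves and reflects countability.

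We can therefore build an elementary chain $\M_0 \rightarrow \M_1 \rightarrow \cdots$ of countable models of $T$, such that $\M_n$ is arithmetically saturated for even $n$ and $\mathbf F\M_n$ is arithmetically saturated for odd $n$. At the odd steps we extend $\mathbf F\M_{n-1}$ and transport the extension back along the equivalence. Let $\M$ be the colimit. Then $\M$ and $\mathbf F\M$ are both countable and arithmetically saturated, and $\mathbf F$ gives an isomorphism between their automorphism groups. Now (a) and (c) follow from Theorem \ref{main}, and (b) follows from Corollary \ref{ZF}.
\end{proof}

Bi-interpretable theories have equivalent categories of models. So by (c), for complete sequential theories with definable Skolem functions, the two notions of sameness coincide.

\section{Where to go from here?}

Our results leave two matters unsettled. Arithmetical saturation was used, beyond recursive saturation, in three places: for the set $A$ in Lemma \ref{wap}, for the ultrafilter in Lemma \ref{Ud}, and for the sequence $(\vec y_s)$ in Theorem \ref{transfer}. We have not removed it.

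\begin{que}
Are any two countable recursively saturated sequential structures with isomorphic automorphism groups bi-interpretable with parameters?
\end{que}

Parameters enter because the Transfer Theorem is confined to the pointwise stabilizer of a submodel. They are natural in Theorem \ref{main}, which compares subgroups of countable index, but they are less so in Theorem \ref{cat}(a).

\begin{que}
For which complete sequential theories does the category of models determine the theory up to bi-interpretability without parameters? In particular, does it do so for the completions of $\mathrm{NF}$ and $\mathrm{NFU}$?
\end{que}

\end{document}
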